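# Thresholds and hitting times for all factors in random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Johansson, Kahn and Vu on the threshold for an $F$-factor, for every fixed graph or uniform hypergraph $F$. We also show that an $F$-factor appears in the random graph process as soon as every vertex lies in a copy of $F$, with high probability, if and only if $F$ is vertex-balanced. The main tool is a rounding theorem: a bounded number of randomly relabelled hypergraphs, each with a fractional perfect matching, together contain a perfect matching with probability bounded away from zero. We also use it to prove that random $k$-out hypergraphs have perfect matchings for constant $k$.

## 1. Introduction

Fix $u\ge2$ and a $u$-uniform hypergraph $F$ with $r$ vertices and at least one edge. We say "graph" for $u$-uniform hypergraph and write $G(n,p)$ for the binomial random graph. Throughout, $n\to\infty$ through multiples of $r$, and "whp" means with probability tending to 1.

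An *$F$-factor* is a family of copies of $F$ whose vertex sets partition $[n]$. The random graph process adds edges in uniformly random order. Let $\tau_{\rm fac}$ be the first time it has an $F$-factor. Let $\tau_{\rm cov}\le\tau_{\rm fac}$ be the first time every vertex lies in a copy of $F$.

Write $e(A)$ for the number of edges of $F$ inside $A\subseteq V(F)$, and put
$$d=\max_{|A|\ge2}\frac{e(A)}{|A|-1}.$$
A nonempty set $A$ is *tight* if $e(A)=d(|A|-1)$. The graph $F$ is *vertex-balanced* if every vertex lies in a tight set of size at least 2. It is *strictly 1-balanced* if $V(F)$ is the only tight set of size at least 2.

Let $F$ be vertex-balanced. An *atom at $x$* is a rooted graph $(F[A],x)$, where $A$ is minimal among the tight sets properly containing $\{x\}$. Put
$$s=\max_{x\in V(F)}\ \min\{e(A):A\text{ an atom at }x\}.$$
A *transversal* is a set $\mathcal T$ of isomorphism types of atoms that contains, for every $x$, the type of some atom at $x$. Define
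$$\kappa=\min_{\mathcal T}\sum_{A\in\mathcal T,\ e(A)=s}\frac1{\operatorname{aut}(A)},\qquad p^*=n^{-1/d}\Big(\frac{\log n}{\kappa}\Big)^{1/s}.$$
Here automorphisms fix the root, and the minimum is over transversals whose members have at most $s$ edges. By the definition of $s$, we have $\kappa>0$.

### Previous results

Johansson, Kahn and Vu [12, Conjecture 1.1 and Lemma 1.4] conjectured that the threshold for an $F$-factor is $n^{-1/d}(\log n)^{1/s}$ if $F$ is vertex-balanced, and $n^{-1/d}$ otherwise. They also suggested a hitting-time version. The best results I know of are the following.

* **Thresholds.** The conjecture was proved for strictly 1-balanced $F$ in [12], and for non-vertex-balanced $F$ with $u=2$ by Gerke and McDowell [8]. For general $F$, the theorem of Frankston, Kahn, Narayanan and Park [6] gives the upper bound $O(n^{-1/d}\log n)$.
* **Sharp thresholds.** Kahn [13] found the sharp threshold and the hitting time when $F$ is a single edge (Shamir's problem). Couplings of Riordan [16], Heckel [9], and Burghart, Heckel, Kaufmann, Müller and Pasch [2] transfer the sharp threshold to all strictly 1-balanced $F$ with $u=2$.
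* **Hitting times.** Heckel, Kaufmann, Müller and Pasch [10] proved that whp $\tau_{\rm fac}=\tau_{\rm cov}$ for complete $F$, and asked about strictly 1-balanced $F$. Burghart, Kaufmann, Müller and Pasch [3] treated the subclass of "nice" $F$. The case of trees is due to Łuczak and Ruciński [14].

### New results

**Theorem 1.**

(a) *If $F$ is vertex-balanced, then whp $\tau_{\rm fac}=\tau_{\rm cov}$. Moreover, for fixed $a>0$, whp $G(n,ap^*)$ has an $F$-factor if $a>1$, and has none if $a<1$.*

(b) *Otherwise the threshold for an $F$-factor is $n^{-1/d}$, and whp $\tau_{\rm cov}<\tau_{\rm fac}$.*

This proves the Johansson–Kahn–Vu conjecture in full and answers the question of [10]. The substance is in (a). For example, if $F$ is a 5-cycle with one chord, the sharp threshold is $n^{-2/3}(\log n)^{1/6}$. We do not determine a sharp constant in (b).

The proof uses neither the results of [12, 13] nor their entropy method, so it also gives a new solution of Shamir's problem. It rests on the next theorem. A *fractional perfect matching* of an $r$-uniform hypergraph (an *$r$-graph*) is a nonnegative edge weighting with total weight 1 at every vertex.

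**Theorem 2.** *For every $r\ge2$ there are $k\in\mathbb N$ and $c>0$ such that the following holds for all large $n$ divisible by $r$. Let $H_1,\dots,H_k$ be $r$-graphs on $[n]$, each with a fractional perfect matching. Let $\pi_1,\dots,\pi_k$ be independent uniform permutations of $[n]$. Then $\bigcup_j\pi_jH_j$ has a perfect matching with probability at least $c$.*

In the *$K$-out $r$-graph*, every vertex independently chooses $K$ uniformly random $r$-sets containing it. Devlin and Kahn [5] proved that it whp has a fractional perfect matching for some constant $K$. They predicted the same for perfect matchings, and we confirm this.

**Theorem 3.** *For every $r\ge3$ there is $K$ such that the $K$-out $r$-graph whp has a perfect matching.*

### Tools and credit

Theorem 2 is proved by a weighted second moment argument in the spirit of Achlioptas and Peres [1]. The unweighted method was applied to regular hypergraphs in [4]. Lemma 5 is from [5]. The analysis of atoms follows Spencer [17], Step 3 of Section 5 adapts Riordan's coupling [16], and Section 6 uses Friedgut's approach to sharp thresholds [7].

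We use the inequalities of Harris and Janson [11]. Given a family of edge sets, let $\mu$ be the expected number present in $G(n,p)$. Let $\Delta$ be the expected number of ordered pairs of distinct present members that share an edge. Janson's inequalities state that
$$\mathbb P(\text{none is present})\le\min\{e^{-\mu+\Delta},\ e^{-\mu^2/(\mu+\Delta)}\}.$$
Other cited results are stated where they are used. The letters $k,c$ always denote the constants of Theorem 2.

## 2. Rounding fractional perfect matchings

Call $Y$ *$\sigma^2$-subgaussian* if $\mathbb Ee^{\lambda Y}\le e^{\sigma^2\lambda^2/2}$ for all real $\lambda$. This implies $\mathbb E\exp(Y^2/(4\sigma^2))\le\sqrt2$.

**Lemma 4.** *There is $\alpha=\alpha(r)>0$ such that the following holds for all sufficiently large $\ell\le\alpha n$ divisible by $r$. Let $H$ be an $r$-graph on $[n]$ with a fractional perfect matching. Then there is a random $\ell$-set $X$, always the vertex set of a matching of $H$, such that for every $\ell$-set $S$,*
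$$\mathbb E\exp\Big(\frac6\ell\big(|X\cap S|-\ell^2/n\big)^2\Big)\le3.$$

*Proof.* Normalise the fractional matching to a probability measure $\nu$ on the edges. Every vertex lies in a $\nu$-random edge with probability $r/n$. Sample $N=4\ell/r$ independent edges $e_1,\dots,e_N$ from $\nu$. For an edge $f$, let $h_i(f)$ be the probability that $f$ misses $e_1,\dots,e_{i-1}$. For small $\alpha$ we have $h_i(f)\ge1-Nr^2/n\ge3/4$.

If $e_i$ misses all earlier samples, accept it with probability $1/(2h_i(e_i))$. Otherwise reject it. Let $I_i$ indicate acceptance. Then
$$\mathbb P(I_i=1,\ e_i=f)=\nu(f)/2.\tag{1}$$
Given any past, $e_i$ is accepted with probability at least $3/8$. So for large $\ell$, with probability at least $1/2$, at least $\ell/r$ edges are accepted. Let $X$ be the union of the first $\ell/r$ accepted edges, conditioned on this event. We make our estimates before conditioning, which costs a factor 2.

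Put $w(f)=|f\cap S|-r\ell/n$. Under $\nu$ it has mean zero and variance at most $r^2\alpha$, and $|w|\le r$. Let $T$ be the time of the $(\ell/r)$-th acceptance, or $N$ if there is none. It suffices to show that $Y=\sum_{i\le T}I_iw(e_i)$ satisfies $\mathbb Ee^{6Y^2/\ell}\le\sqrt2$. Let
$$b_i=\mathbb E[I_iw(e_i)\mid\text{past}]=\sum_f\frac{\nu(f)w(f)}{2h_i(f)}\,\mathbf 1[f\text{ misses }e_1,\dots,e_{i-1}],$$
and let $M=\sum_{i\le T}(I_iw(e_i)-b_i)$. Then $|Y|\le|M|+\sum_{i\le N}|b_i|$.

By (1), $\mathbb Eb_i=0$. Changing one sample changes $b_i$ by at most $2r^3/n$. By the bounded differences inequality, $Nb_i$ is subgaussian with parameter $N^3r^6/n^2\le64r^3\alpha^2\ell$. For small $\alpha$ this is at most $\ell/100$.

Given the past, an increment $D$ of the martingale $M$ has mean zero, $|D|\le2r$, and variance at most $r^2\alpha$. If $|\lambda|\ge800r$, then $\lambda D\le\lambda^2/400$. For smaller $|\lambda|$,
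$$\mathbb E[e^{\lambda D}\mid\text{past}]\le1+\lambda^2r^2\alpha e^{1600r^2}\le e^{\lambda^2/400},$$
provided $\alpha$ is small. So $M$ is subgaussian with parameter $N/200\le\ell/100$. By convexity,
$$\mathbb Ee^{6Y^2/\ell}\le\frac12\mathbb Ee^{24M^2/\ell}+\frac1{2N}\sum_{i\le N}\mathbb Ee^{24(Nb_i)^2/\ell}\le\sqrt2.\qquad\square$$

**Proof of Theorem 2.** Fix $k\ge\max(4,2/\alpha)$. Implicit constants may depend on $k$. Write $n=n_1+\dots+n_k$, where each $n_j$ is a multiple of $r$ in $[n/(2k),2n/k]$. Independently for each $j$, take the random $n_j$-set $X_j$ that Lemma 4 gives for $H_j$. Define
$$Z=\mathbb P\big(\pi_1X_1,\dots,\pi_kX_k\text{ partition }[n]\ \big|\ \pi_1,\dots,\pi_k\big).$$
If $Z>0$, there is a perfect matching. So it suffices to prove $\mathbb EZ^2=O((\mathbb EZ)^2)$.

The mean $\mathbb EZ$ is the probability that independent uniform sets of sizes $n_1,\dots,n_k$ partition $[n]$. Let $q_j$ be the law of the intersection size of two independent uniform $n_j$-sets. Let $Q$ be the law of $(|A_j\cap A_j'|)_{j\le k}$, where $(A_j)$ and $(A'_j)$ are independent uniform partitions with part sizes $n_j$.

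Let $X'_j$ be an independent copy of $X_j$, and put $t_j=|X_j\cap X_j'|$. Given $X_j$ and $X'_j$, the pair $(\pi_jX_j,\pi_jX_j')$ is uniform among pairs of $n_j$-sets with intersection size $t_j$. Bayes' formula therefore gives
$$\frac{\mathbb EZ^2}{(\mathbb EZ)^2}=\mathbb E\,\frac{Q(t_1,\dots,t_k)}{\prod_jq_j(t_j)}.\tag{2}$$

We use the following observation. Place independent Poisson variables with means $\Theta(n)$ on the edges of a fixed connected bipartite graph with $b$ vertices. Then the sums at the vertices take any prescribed values with probability $O(n^{-(b-1)/2})$. Indeed, once the variables off a spanning tree are fixed, those on the tree are determined.

The table $(|A_i\cap A_j'|)$ is distributed as a table of independent Poisson variables with means $n_in_j/n$, conditioned on its row and column sums. The conditioning event has probability $\Theta(n^{-(2k-1)/2})$. To see this, note that the total is $n$ with probability $\Theta(n^{-1/2})$. Given that, the row sums and column sums are independent multinomial vectors, each required to equal its mean.

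The off-diagonal cells form a connected bipartite graph on $2k$ vertices. With $\lambda_j=n_j^2/n$, the observation gives
$$Q(t_1,\dots,t_k)=O(1)\prod_j\operatorname{Po}_{\lambda_j}(t_j),\tag{3}$$
where $\operatorname{Po}_\lambda$ is the Poisson mass function.

Represent $q_j$ in the same way by a $2\times2$ table. The conditioning event now has probability $O(n^{-3/2})$. If the first cell equals $t$, then each of the other three cells differs from its mean by $|t-\lambda_j|$. These three means are at least $n_j/2$. Stirling's formula and $\log y\le y-1$ give $\operatorname{Po}_\mu(z)\ge e^{-(z-\mu)^2/\mu}/(e\sqrt n)$ for integers $0\le z\le n$. Hence, for $0\le t\le n_j$,
$$q_j(t)=\Omega(1)\operatorname{Po}_{\lambda_j}(t)\,e^{-6(t-\lambda_j)^2/n_j}.\tag{4}$$

By (3), (4) and independence, the ratio (2) is $O(1)\prod_j\mathbb Ee^{6(t_j-\lambda_j)^2/n_j}$. Each factor is at most 3, by Lemma 4 with $S=X'_j$. $\square$

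## 3. A completion lemma

The random $r$-graphs in our application need not have fractional perfect matchings. We repair them by removing a few vertices, in a way that preserves their symmetry and independence.

**Lemma 5** (Devlin and Kahn [5]). *An $r$-graph with no fractional perfect matching has a **barrier**: disjoint vertex sets $X,Y$ with $|Y|<(r-1)|X|$, such that every edge meeting $X$ meets $Y$.*

*Proof.* By Farkas' lemma there are real vertex weights $w$ with negative total and with nonnegative sum on each edge. For $t>0$, every edge meeting $X_t=\{w<-(r-1)t\}$ meets $Y_t=\{w>t\}$. Also $\int_0^\infty(|Y_t|-(r-1)|X_t|)\,dt=\sum_vw(v)<0$. So some $(X_t,Y_t)$ is a barrier. $\square$

A *flower at $v$* is a family of sets, called *petals*, that contain $v$ and are otherwise pairwise disjoint. An $r$-graph on $n$ vertices is a *$\theta$-expander* if:

* **(E1)** every set of at least $n/(8r)$ vertices contains an edge;
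* **(E2)** whenever $X\subseteq Z$, $|X|\ge\theta n$ and $|Z|\le\min(2rk|X|,n/2)$, some edge has one vertex in $X$ and all its other vertices outside $Z$.

**Lemma 6.** *Let $H_0$ be a fixed $r$-graph on $[n]$ with maximum degree at most $D$ and with a flower of $m$ edges at every vertex. Suppose that $\theta\to0$ and $n(2kr^2D^2\theta)^{m/r}\to0$. Let $H_1,\dots,H_k$ be independent random $r$-graphs on $[n]$ with permutation-invariant laws, each whp a $\theta$-expander. Then $H_0\cup\dots\cup H_k$ has a perfect matching with probability at least $c-o(1)$.*

*Proof.* Start with $W=[n]$ and repeat the following round.

1. If all of $H_1[W],\dots,H_k[W]$ have fractional perfect matchings, stop successfully.
2. Otherwise take the least $j$ for which $H_j[W]$ has none, and choose a uniformly random barrier $(X,Y)$ of $H_j[W]$. If the sets $X$ chosen so far have total size greater than $k\theta n$, abort.
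3. *Request* the vertices of $X$ in uniformly random order. If a requested vertex is still in $W$, take its first petal contained in $W$ and remove that petal from $W$. If there is no such petal, abort.

*Symmetry.* The *record* of a completed round consists of $j$ and the ordered set $X$. The records determine $W$. Given $H_1,\dots,H_k$, the probability of a sequence of records has the form $\prod_jf_j(H_j)$. Each factor of $f_j$ is either the indicator that $H_j[W']$ has a fractional perfect matching, or the probability that $H_j[W']$ produces a specified ordered set $X$. In each factor, $W'$ contains the current $W$ and $X$ is disjoint from it. So, conditional on the records, the $H_j$ are independent, and each has a law invariant under permutations of $W$.

On a successful stop, Theorem 2 therefore gives a perfect matching of $W$ with conditional probability at least $c$. The removed petals complete it. It remains to show that aborting is unlikely.

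*Aborting in step 2.* Suppose this happens while all $H_j$ are $\theta$-expanders. Let $R$ be the total size of the chosen sets $X$, which are disjoint. The last $X$ contains no edge of its $H_j$, so $R\le k\theta n+n/(8r)$ by (E1). Let $Z$ be the union of all removed petals and all chosen sets $X$ and $Y$. Then $|Z|\le2rR\le n/2$.

For some $j$, the union $X^*$ of the sets $X$ chosen for $H_j$ has size at least $R/k\ge\theta n$. By (E2), some edge of $H_j$ has one vertex $x\in X^*$ and all others outside $Z$. In the round in which $x\in X$, this edge lay inside $W$ and missed $Y$. This contradicts the definition of a barrier.

*Aborting in step 3.* Given the earlier records, $j$ and $|X|$, the ordered set $X$ is a uniform sequence of distinct vertices of $W$, by symmetry. So each of the at most $k\theta n$ requests is conditionally uniform on at least $n/2$ vertices.

Fix $v$. At most $r^2D^2$ vertices have a petal meeting the flower at $v$. To abort at $v$, at least $m/r$ of them must be requested. This has probability at most $(2kr^2D^2\theta)^{m/r}=o(1/n)$. A union bound over $v$ finishes the proof. $\square$

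## 4. Tiles

The function $e(\cdot)$ is supermodular. So if two tight sets intersect, their union and intersection are tight. The maximal tight sets therefore partition $V(F)$; call them *blocks*. Every tight set induces a connected graph, since a disconnected set $A$ has $e(A)\le d(|A|-2)$.

Let $F^\circ$ be the spanning subgraph of $F$ formed by the edges inside blocks. A *tile* is a copy of $F[K]$ for a block $K$. The definition of $d$ gives:

**(T)** If the vertices of a tile $T$ are partitioned into $j$ nonempty parts, at least $d(j-1)$ edges of $T$ lie inside no part. In particular, if a set $S$ meets $T$, at least $d|V(T)\setminus S|$ edges of $T$ are not inside $S$.

The edges between blocks can be supplied by a much sparser random graph.

**Lemma 7.** *There is $\gamma>0$ such that, for any fixed $F^\circ$-factor $\Phi$ on $[n]$ and any $p\ge n^{-1/d-\gamma}$, whp $\Phi\cup G(n,p)$ has an $F$-factor.*

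*Proof.* We use the following theorem from [6]. Suppose a random set $S$ has size at most $\ell$ and satisfies $\mathbb P(S_0\subseteq S)\le q^{|S_0|}$ for all $S_0$. Then a binomial random set of density $Cq\log\ell$ contains some possible value of $S$ with probability tending to 1 as $\ell\to\infty$. Here $C$ is an absolute constant.

A union of $j\ge2$ blocks is not tight, so it spans fewer than $d(j-1)$ edges outside $F^\circ$. Hence it spans at most $d'(j-1)$ such edges, for a fixed $0<d'<d$.

Let $N=n/r$. Independently for each block, label its $N$ copies in $\Phi$ by a uniform bijection with $[N]$. Tiles with the same label form a copy of $F^\circ$. Let $S$ be the set of edges needed to complete these to copies of $F$.

Suppose $\mathbb P(S_0\subseteq S)>0$. Join two tiles if they meet a common edge of $S_0$, and let the nontrivial components have sizes $j_1,\dots,j_t$. Then $J=\sum_i(j_i-1)\ge|S_0|/d'$. If $S_0\subseteq S$, the tiles in each component share a label. Since $(N-i)!/N!\le(e/N)^i$,
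$$\mathbb P(S_0\subseteq S)\le N^t(e/N)^{J+t}\le(e^2/N)^{|S_0|/d'}.$$
So any $\gamma<1/d'-1/d$ works. $\square$

**Lemma 8.** *If $\lambda=pn^{1/d}\to\infty$, then whp the $r$-graph of vertex sets of copies of $F$ in $G(n,p)$ is a $\theta$-expander, where $\theta=\exp(-\lambda^{2/3})$.*

*Proof.* Fix $X,Z$ as in (E2). Consider embeddings of $F$ that send a fixed vertex into $X$ and all others outside $Z$. If two embeddings share $i$ vertices and $f\ge1$ edges, then $f\le d(i-1)$. Such pairs contribute
$$O\big(1/(|X|n^{i-1}p^f)\big)=O\big(1/(\lambda|X|)\big)$$
to $(\mu+\Delta)/\mu^2$. By Janson's inequality, none is present with probability $e^{-\Omega(\lambda|X|)}$.

The number of pairs $(X,Z)$ with $|X|=j$ is at most $e^{O(j\log(e/\theta))}=e^{o(\lambda j)}$, so (E2) follows by a union bound. For (E1), the same calculation gives failure probability $e^{-\Omega(\lambda n)}$ for each of at most $2^n$ sets. $\square$

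**Proof of Theorem 1(b).** Some block is a single vertex $x$.

Suppose $pn^{1/d}\to\infty$, and use two independent rounds of density $p/2$. In the first, (E1) lets us greedily find $n/r$ disjoint copies of $F^\circ-x$, because at least $n/r$ vertices remain throughout. With the leftover vertices these form an $F^\circ$-factor. Lemma 7, applied to the second round, gives an $F$-factor.

If $pn^{1/d}\to0$, a block with at least two vertices has $o(n)$ expected copies. So whp there is no $F$-factor.

Finally, take $p=n^{-1/d-\eta}$ for a small constant $\eta>0$. Two embeddings sending $x$ to a given vertex, and sharing $i\ge2$ vertices, share $f<d(i-1)$ edges. Thus $n^{i-1}p^f=n^{\Omega(1)}$. By Janson's inequality, whp every vertex lies in a copy of $F$. Since whp there is no factor at this density, whp $\tau_{\rm cov}<\tau_{\rm fac}$. $\square$

From now until Section 6, $F$ is vertex-balanced. Put
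$$L=(\log n)^{1/s},\qquad m=\lceil(\log n)/\sqrt L\rceil.$$
Write $\operatorname{polylog}$ for any quantity that is at most $(\log n)^{O(1)}$. For $p=\Theta(p^*)$ and bounded integers $j,f$,
$$n^jp^f=\Theta(n^{j-f/d}L^f),\quad\text{where } j-f/d=0\ \text{ or }\ |j-f/d|\ge1/(rd).\tag{5}$$
Call a vertex *weak* in a graph if there is no flower of $m$ tiles at it.

**Lemma 9.** *Fix $a>0$ and let $p=ap^*$. In $G(n,p)$:*

1. *If $a<1$, then whp some vertex lies in no tile.*
2. *If $|R|\in\{1,2\}$, then all vertices of $R$ are weak with probability at most $n^{-|R|a^s+o(1)}$.*
3. *Whp every vertex lies in at most $\operatorname{polylog}$ tiles.*

*Proof.* For a transversal $\mathcal T$ put $\mu(\mathcal T)=\sum_{A\in\mathcal T}(pn^{1/d})^{e(A)}/\operatorname{aut}(A)$. By the definition of $p^*$,
$$\min_{\mathcal T}\mu(\mathcal T)=(a^s+o(1))\log n.$$

Assign a transversal $\mathcal T_v$ to each $v\in R$. Call a rooted copy *relevant* if its root is some $v\in R$, its type is in $\mathcal T_v$, and it has no other vertex in $R$. We claim that for every set $Y$ of $O(\log n)$ vertices outside $R$,
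$$\mathbb P(\text{no relevant copy avoiding }Y\text{ is present})=\exp\Big(-\sum_{v\in R}\mu(\mathcal T_v)+o(1)\Big).\tag{6}$$

The expected number of these copies is $\sum_v\mu(\mathcal T_v)+o(1)$. By the inequalities of Harris and Janson, it suffices to check that $\Delta=o(1)$. Let two distinct relevant copies share $i$ vertices and $f\ge1$ edges.

* If their roots agree, then $f<d(i-1)$. Otherwise the shared vertices would be tight in both atoms, and minimality would force the copies to coincide. These pairs contribute $\operatorname{polylog}/(n^{i-1}p^f)=o(1)$.
* If their roots differ, then $f\le d(i-1)$. These pairs contribute $\operatorname{polylog}/(n^ip^f)=o(1)$.

This proves (6).

*Part 1.* Take $\mathcal T$ minimising $\mu(\mathcal T)$, and count the vertices that root no copy of a type in $\mathcal T$. By (6), the mean is $n^{1-a^s+o(1)}\to\infty$, and the second moment is asymptotic to the square of the mean. So whp such a vertex exists. It lies in no tile.

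*Part 2.* Fix $0<a'<a$. Let $G(n,p)$ contain independent random graphs $G'$ and $G''$ of densities $a'p^*$ and $(a-a')p^*$. Call $v$ *poor* if, for some transversal $\mathcal T_v$, no type in $\mathcal T_v$ has a flower of $2rm$ copies rooted at $v$ in $G'$.

Suppose all vertices of $R$ are poor. Take a maximal family of relevant copies in $G'$ that are pairwise disjoint outside $R$. It has $O(m)$ members, and every relevant copy in $G'$ meets its set $Y$ of non-root vertices. The expected number of such disjoint families of size $O(m)$ is at most $\operatorname{polylog}^{O(m)}=n^{o(1)}$. All edges of a family meet $Y$, so its presence is independent of the event in (6). Summing over the boundedly many transversals gives
$$\mathbb P(\text{all vertices of }R\text{ are poor})\le n^{-|R|(a')^s+o(1)}.$$
Since $a'<a$ is arbitrary, it remains to show that a vertex $v$ that is not poor is weak with conditional probability $n^{-\omega(1)}$.

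For such a $v$ there is an $x\in V(F)$ all of whose atoms have flowers of size $2rm$ at $v$ in $G'$. Distinct atoms at $x$ meet only in $x$. Their union $C$ is tight, and so spans no edges besides those of the atoms. Greedily, $G'$ contains a flower $C_1,\dots,C_{2m}$ of copies of $(F[C],x)$ rooted at $v$. Let $K$ be the block containing $x$. If $K=C$ we are done.

Otherwise consider *extensions* of the $C_i$ to copies of $F[K]$, with new vertices outside $\bigcup_iC_i$. An extension is *present* if all its edges that contain a new vertex lie in $G''$. The expected number of present extensions is $\operatorname{polylog}$.

Fix at least $m$ of the $C_i$ and a set $Y$ of $O(m)$ further vertices. Apply Janson's inequality to the extensions of these $C_i$ that avoid $Y$. Let two extensions share $j$ new vertices and $f\ge1$ new edges.

* If they extend the same $C_i$, then $f\le dj$ because $C$ is tight. These pairs contribute $O(1/(mn^jp^f))=O(1/(mL))$ to $(\mu+\Delta)/\mu^2$.
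* If they extend different $C_i$, their common edges lie on $v$ and the $j$ common new vertices. The corresponding subset of $V(F)$ contains $x$ but no atom at $x$, so it is not tight. Thus $f<dj$, and the contribution is $n^{-\Omega(1)}$.

So none of these extensions is present with probability $e^{-\Omega(mL)}$.

Now take a maximal family of present extensions of distinct $C_i$ with disjoint new vertices. If $v$ is weak, the family has fewer than $m$ members. The remaining $C_i$ have no present extension avoiding its set $Y$ of new vertices. Summing over families as before bounds the probability by $\operatorname{polylog}^me^{-\Omega(mL)}=n^{-\omega(1)}$.

*Part 3.* Let $j=\lceil\log n\rceil$, and condition on the presence of at most $j$ tiles through $v$. By (T), a further tile through $v$ with $i$ vertices outside these tiles needs at least $di$ new edges. By (5), the conditional expected number of tiles through $v$ is therefore at most some $D=\operatorname{polylog}$. So the $j$-th moment of the number of tiles through $v$ is at most $D^j$. By Markov's inequality, this number exceeds $e^2D$ with probability at most $n^{-2}$. $\square$

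## 5. Proof of Theorem 1(a)

Let $\tau\le\tau_{\rm cov}$ be the first time every vertex lies in a tile, and let $G(\tau)$ be the graph at that time. We show that whp $G(\tau)$ has an $F$-factor. The sharp threshold then follows from parts 1 and 2 of Lemma 9.

### Step 1. Setting up the process

Take $\gamma<\min(1/4,1/(rd))$ as in Lemma 7. Put $\delta=\gamma/2$, and choose a small $\varepsilon>0$ with $(1-2\varepsilon)^s>1-\delta$. Let $G_0,G_1,G_2,G_3$ be independent binomial random graphs with respective densities
$$(1-2\varepsilon)p^*,\qquad p_1=\varepsilon p^*,\qquad 2p^*,\qquad n^{-\gamma}p^*.$$
Put $G^-=G_0\cup G_1\cup G_3$ and $G^+=G^-\cup G_2$. Let $\prec$ be an independent uniform order of all $u$-sets. List the edges of $G^-$, then those of $G^+\setminus G^-$, then the rest, each group in the order $\prec$. By symmetry this is the random graph process. By Lemma 9, whp $G^-\subseteq G(\tau)\subseteq G^+$.

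Let $B$ be the set of weak vertices of $G_0$. Whp the following hold.

* **(P1)** $|B|\le n^{1/4}$, every vertex lies in at most $\operatorname{polylog}$ tiles of $G^+$, and every set of at least $n/(8r)$ vertices contains a copy of $F^\circ$ in $G_0$.
* **(P2)** No tile of $G^+$ meeting $B$ uses an edge of $G_3$.
* **(P3)** Every set $S$ of at most $4r^2$ vertices that meets $B$ spans at most $d(|S|-1)$ edges of $G^+$. The inequality is strict if $|S\cap B|\ge2$.

Property (P1) follows from Lemmas 8 and 9. For the others, note that being weak is a decreasing event. By Harris' inequality, given that a specified subgraph is present, one specified vertex is weak with probability at most $n^{-1+\delta}$. For two specified vertices the bound is $n^{-2+2\delta}$.

By (5), the expected number of tiles using an edge of $G_3$ is at most $n^{1-\gamma}\operatorname{polylog}$. The same bound holds for bounded sets $S$ spanning more than $d(|S|-1)$ edges. For bounded sets spanning at least $d(|S|-1)$ edges, the bound is $n\operatorname{polylog}$. Markov's inequality now gives (P2) and (P3).

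A *coloured tile* is a tile with a colour from $\{0,1,2\}$ on each edge. It is present if each edge of colour $i$ lies in $G_i$. We expose three things:

* the order $\prec$;
* all present tiles that are entirely of colour 0, which determine $B$;
* all present coloured tiles that meet $B$.

Call this information $\mathcal D$. Distances below refer to the relation of lying in a common exposed tile.

For $v\in B$, let $T_v$ be an exposed tile through $v$ whose $\prec$-last edge of colour 2 is as early as possible. Tiles with no edge of colour 2 count as earliest. Whp,
$$T_v\text{ exists and }T_v\subseteq G(\tau)\quad\text{for all }v\in B.\tag{7}$$
Indeed, $G(\tau)=G^-\cup J$ for an initial segment $J$ of $G_2$. It contains a tile through $v$, which lies in $G_0\cup G_1\cup J$ by (P2). Hence so does $T_v$.

### Step 2. Covering the neighbourhood of $B$

**Claim A.** *Whp there is a family $\mathcal M$ of disjoint exposed tiles such that:*

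1. *$\mathcal M$ consists of the $T_v$ and of colour-0 tiles, and can be grouped into $o(n)$ copies of $F^\circ$;*
2. *$\mathcal M$ covers every vertex within distance $r$ of $B$;*
3. *every uncovered vertex has a flower of at least $m/2$ colour-0 tiles avoiding $\mathcal M$.*

*Proof.* Assume (P1)–(P3) and (7). Fix a flower of $m$ colour-0 tiles at each vertex outside $B$. By (T), a connected union $S$ of tiles spans at least $d(|S|-1)$ edges. So by (P3), distinct vertices of $B$ are at distance greater than $4r\ge2r+4$.

Fix $v\in B$. Call a set $S\ni v$ *$v$-tight* if it spans exactly $d(|S|-1)$ edges of $G^+$. All sets to which we apply this notion have at most $4r^2$ vertices, so (P3) applies to them. By supermodularity, unions and intersections of $v$-tight sets are $v$-tight. By (T), so is the union of a $v$-tight set with a tile meeting it. Moreover:

$(*)$ *If $S$ is $v$-tight and $z\notin S$, then at most one petal at $z$ meets $S$.*

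Indeed, two such petals $P,P'$ would be edge-disjoint. By (T), the set $S\cup P\cup P'$ would span at least
$$d(|S|-1)+d|P\setminus S|+d|P'\setminus S|=d|S\cup P\cup P'|$$
edges, contrary to (P3).

Let $U_v$ be the ball of radius $r$ about $v$. Each $z\in U_v$ lies in a $v$-tight subset of $U_v$ of size at most $r^2$, namely a shortest chain of tiles from $v$. Let $S_z$ be the intersection of all $v$-tight subsets of $U_v$ of size at most $r^2$ that contain $z$. It is $v$-tight, and $z\in S_w$ implies $S_z\subseteq S_w$.

Go through $U_v$ in order of nondecreasing $|S_z|$. Start with $v$ and choose $P_v=T_v$. For each later $z$ that is not yet covered, choose a petal $P_z$ at $z$ disjoint from the tiles already chosen. To see that this is possible, consider the earlier tiles $P_w$.

* If $z\in S_w$, then $S_z=S_w$, so $w\in S_z$. There are at most $r^2$ such $w$, and their tiles meet at most $r^3$ petals at $z$.
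* For every other $w$, the set $S_w\cup P_w$ is $v$-tight and avoids $z$. By $(*)$ applied to unions of two such sets, these tiles together meet at most one petal at $z$.

Since $m\to\infty$, a petal is available. A vertex that is still uncovered at the end avoids every $S_w\cup P_w$, so by $(*)$ it loses at most one petal.

The tiles chosen for $v$ lie within distance $r+1$ of $v$. Hence the choices for different $v\in B$ are disjoint, and no flower meets tiles chosen for two of them.

We have chosen at most $n^{1/4}\operatorname{polylog}$ tiles. Complete them one at a time to copies of $F^\circ$. For each, take the missing blocks from a colour-0 copy of $F^\circ$ at distance at least 3 from everything chosen so far. This is possible by (P1), since only $o(n)$ vertices are excluded. A flower that meets the added blocks meets no other chosen tile, so it loses at most $r$ petals. $\square$

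The existence of $\mathcal M$ depends only on $\mathcal D$. So does (P1), if we count only exposed tiles in its degree bound. Fix a value of $\mathcal D$ with these two properties, and fix $\mathcal M$. Let $V'$ be the set of uncovered vertices. Its size is $(1-o(1))n$ and is divisible by $r$. Steps 3 and 4 are conditional on $\mathcal D$.

### Step 3. Recovering independent edges

**Claim B.** *The graph $G_1[V']$ can be coupled so that whp it contains a binomial random graph $\xi$ on $V'$ of density $p_1/2$.*

*Proof.* Let $E$ be the set of coloured edges in exposed tiles. Let $\omega$ be the set of all other present coloured edges. Its law is the product law conditioned on a decreasing event $\mathcal N$: that $E\cup\omega$ contains no unexposed tile that is entirely of colour 0 or meets $B$.

Let $\Omega_1$ be the set of possible colour-1 edges inside $V'$. It is disjoint from $E$, by Claim A(2). Write $\omega_1=\omega\cap\Omega_1$ and $\omega_2=\omega\setminus\Omega_1$. Call $e\in\Omega_1$ *blocked* if $E\cup\omega\cup\{e\}$ contains a tile that uses $e$ and meets $B$. This is an increasing event that does not depend on whether $e\in\omega$. Given all other coordinates, $e$ is present with probability 0 if it is blocked, and $p_1$ otherwise.

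Reveal the coordinates in $\Omega_1$ one at a time. Let $b_e$ be the conditional probability that $e$ is blocked, just before it is revealed. Then $e$ is present with conditional probability $p_1(1-b_e)$.

* If $b_e\le1/2$, put $e$ in $\xi$ only if it is present, and then with probability $1/(2(1-b_e))$.
* If $b_e>1/2$, put $e$ in $\xi$ independently with probability $p_1/2$.

Then $\xi$ has the required law, and
$$\mathbb P(\xi\not\subseteq G_1)\le\sum_ep_1\,\mathbb P(b_e>1/2)\le4\sum_ep_1\,\mathbb Eb_e^2.$$

Let $\mathbb E_0$ denote expectation under the unconditioned product law. Let $\beta_e(\omega_1)$ be the probability that $e$ is blocked when $\omega_2$ is drawn from that law. By Harris' inequality in $\omega_2$, the probability that $e$ is blocked given $\omega_1$ and $\mathcal N$ is at most $\beta_e$. The function $\beta_e$ is increasing. So Jensen's inequality and then Harris' inequality give
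$$\mathbb Eb_e^2\le\mathbb E_0[\beta_e^2\mid\mathcal N]\le\mathbb E_0\beta_e^2.$$

Now draw $\omega_1$ and two copies $\omega_2,\omega_2'$ independently from the product law. Then $\sum_ep_1\mathbb E_0\beta_e^2$ is at most the expected number of triples $(e,T,T')$, where
$$T\subseteq E\cup\omega_1\cup\omega_2\quad\text{and}\quad T'\subseteq E\cup\omega_1\cup\omega'_2$$
are coloured tiles that both meet $B$ and both contain $e\in\Omega_1$.

First count the tiles $T$. Recall that $E$ has maximum degree $\operatorname{polylog}$. Suppose the spanning subgraph $T\cap E$ of $T$ has $j$ components. There are at most $|B|n^{j-1}\operatorname{polylog}$ choices for $T$. By (T), each needs at least $d(j-1)$ random edges. By (5), the expected number of pairs $(e,T)$ is at most $|B|\operatorname{polylog}$.

Given $(e,T)$, call the edges of $E\cup(T\cap\Omega_1)$ *old*. All other edges of $T'$ are present independently of $T$, each with probability $O(p^*)$. Suppose the old edges divide $V(T')$ into $j$ components.

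A component containing a vertex of $B$ contains no edge of $\Omega_1$. Otherwise a path of fewer than $r$ edges of $E$ would join $B$ to $V'$, contrary to Claim A(2). So one component contains $e$, and a different one meets $B$. This leaves at most $|B|n^{j-2}\operatorname{polylog}$ choices for $T'$, each needing at least $d(j-1)$ further edges. The expected number of $T'$ is thus at most $|B|\operatorname{polylog}/n$.

Altogether $\mathbb P(\xi\not\subseteq G_1)\le|B|^2\operatorname{polylog}/n=o(1)$. $\square$

### Step 4. Completing the factor

We construct an $r$-graph $H_0$ on $V'$, depending only on $\mathcal D$. For each $v\in V'$, take $\lceil m/2\rceil$ of the petals given by Claim A, and enlarge them one at a time to copies of $F^\circ$. Take the missing blocks from a colour-0 copy of $F^\circ$ in $V'$. Require it to avoid the current flower at $v$, and all vertices already used at least $\log^2n$ times for enlargements. This excludes $O(m+mn/\log^2n)=o(n)$ vertices, so it is possible by (P1).

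Let the edges of $H_0$ be the vertex sets of the enlarged petals. Then $H_0$ has maximum degree $D=\operatorname{polylog}$, and a flower of at least $m/2$ edges at every vertex.

Fix an integer $t$. The graph $\xi$ contains a union of $tk$ independent binomial random graphs of density $p_1/(2tk)$. By Lemma 8, the vertex sets of the copies of $F$ in each of them whp form a $\theta$-expander, with $\theta=\exp(-\Theta(L^{2/3}))$. Also
$$n(2kr^2D^2\theta)^{m/(2r)}=n\exp\big(-\Omega(L^{1/6}\log n)\big)\to0.$$
Apply Lemma 6 to $H_0$ and each of $t$ disjoint groups of $k$ of these $r$-graphs. The trials are independent. So $(G_0\cup G_1)[V']$ has an $F^\circ$-factor with probability at least $1-(1-c)^t-o(1)$. As $t$ is arbitrary, it has one whp.

Adding $\mathcal M$ gives an $F^\circ$-factor $\Phi$ of $[n]$, chosen independently of $G_3$. By Lemma 7, whp $\Phi\cup G_3$ has an $F$-factor. Finally, remove the conditioning on $\mathcal D$. By (7) and $G^-\subseteq G(\tau)$, whp $\Phi\cup G_3\subseteq G(\tau)$. This proves Theorem 1. $\square$

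## 6. Proof of Theorem 3

We let vertices choose their edges with replacement. For $r\ge3$ this changes the law by $o(1)$ in total variation.

By [5], for some constant $K_1$ the $K_1$-out $r$-graph whp has a fractional perfect matching. By Theorem 2 and independent repetition, there is a $K$ such that the $(K-1)$-out $r$-graph has a perfect matching with probability at least $2/3$ for large $n$. We show that the $(K+1)$-out $r$-graph has one whp.

We use Bourgain's theorem [7, Appendix] in its form for general product spaces [15, Section 10.5].

> For all $C,\eta>0$ there are $b,\beta>0$ with the following property. Let $f$ be a $\{0,1\}$-valued function of independent finite-valued variables $x_i$. Suppose $\eta\le\mathbb Ef\le1-\eta$ and $\sum_i\mathbb P(\text{resampling }x_i\text{ changes }f)\le C$. Then with probability at least $\beta$, some set $I$ of at most $b$ coordinates satisfies $|\mathbb E[f\mid x_I]-\mathbb Ef|\ge\beta$.

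**An auxiliary model.** The random $r$-graph $\Gamma_t$ has $K$ *slots* at each vertex and $t$ *free slots*, all independent. Each slot is empty with probability $n^{-2/3}$. Otherwise it holds a uniform $r$-set, required to contain $v$ if the slot is at $v$.

Let $\varphi(t)$ be the probability that $\Gamma_t$ has a perfect matching. It is nondecreasing in $t$. Whp no vertex has two empty slots, so $\varphi(t)\ge1/2$. By averaging, we can choose $t\in[n/(10r^2),n/(5r^2)]$ with
$$\varphi(t+1)-\varphi(t)=O(1/n),\qquad\varphi(t+\lceil\sqrt n\rceil)-\varphi(t)=o(1).$$

Let $\rho_j$ be the probability that $\Gamma_t$ has no perfect matching but gains one when $j$ independent uniform $r$-sets are added. Then $\rho_1=O(1/n)$, and $\rho_j=o(1)$ for fixed $j$. By vertex symmetry, resampling any one slot changes the existence of a perfect matching with probability at most $2\rho_1$. So the sum in Bourgain's theorem is $O(1)$.

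Fix $b$. A *pattern* $y$ assigns values to at most $b$ slots. Let $\varphi_y$ be the probability of a perfect matching conditional on $y$. We show that whp all patterns occurring in $\Gamma_t$ satisfy $\varphi_y=\varphi(t)+o(1)$, uniformly. Bourgain's theorem then forces $\varphi(t)\to1$.

**Upper bound on $\varphi_y$.** The value $\varphi_y$ is at most the probability of a perfect matching after the edges of $y$ are added to $\Gamma_t$. A perfect matching uses a pairwise disjoint subfamily of these edges. By symmetry, adding $j$ fixed disjoint edges has the same effect as adding $j$ uniform disjoint edges. Hence
$$\varphi_y\le\varphi(t)+2^b(\rho_b+o(1))=\varphi(t)+o(1).$$

**Lower bound on $\varphi_y$.** View $y$ as a multi-hypergraph, with a mark on $v$ for each empty slot at $v$. Copies of a pattern are obtained by relabelling vertices and free slots. A connected pattern with $i$ vertices, $f$ edges and $z$ marks has $\Theta(n^{i-(r-1)f-2z/3})$ expected copies. An empty free slot forms a component by itself, with $\Theta(n^{1/3})$ expected copies.

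Here $i-(r-1)f$ is 1 minus the cycle rank of the incidence graph. So whp every component of every occurring pattern is either acyclic with at most one mark, or unicyclic with no mark.

Given such a $y$, empty one slot on each cycle to obtain a pattern $y'$. Then $\varphi_y\ge\varphi_{y'}$. Every component of $y'$ is acyclic with at most one mark. So every nonempty subpattern of $y'$ has $\Omega(n^{1/3})$ expected copies.

Let $N$ count the copies of $y'$ occurring in $\Gamma_t$. Copies on disjoint sets of slots are independent. Compatible pairs whose common slots form a subpattern with $\mu$ expected copies contribute $O((\mathbb EN)^2/\mu)$ to $\mathbb EN^2$. Hence $\operatorname{Var}N=O(n^{-1/3})(\mathbb EN)^2$. By symmetry,
$$\varphi_{y'}=\frac{\mathbb E[N\,\mathbf 1(\Gamma_t\text{ has a perfect matching})]}{\mathbb EN}=\varphi(t)+o(1).$$
Therefore $\varphi(t)\to1$.

**Removing the free slots.** It remains to embed the edges in the free slots, whp, in an independent 1-out $r$-graph. They can whp be embedded in a binomial $r$-graph $H$ of density
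$$p=\frac1{2r\binom{n-1}{r-1}},$$
since $H$ has $n/(2r^2)$ expected edges. Comparison with a subcritical branching process shows that whp all components of $H$ have $O(\log n)$ vertices. Since $pn\log^{r-1}n=o(1)$, a first moment bound shows that whp no edge $e$ of $H$ has all its vertices in one component of $H-e$.

Generate $H$ by exploring one component at a time. To process a vertex, decide each undecided $r$-set $e$ containing it, as follows.

Suppose the out-edge of some $w\in e$ has not yet been identified. We know only that it differs from certain previously decided sets. So it equals $e$ with conditional probability $q\ge1/\binom{n-1}{r-1}\ge p$. With probability $p/q$, ask whether it equals $e$. Put $e$ in $H$ exactly when we ask and the answer is yes. If there is no such $w$, put $e$ in $H$ independently with probability $p$.

This gives $H$ the correct law. In the second case, every vertex of $e$ lies in an edge already found, and none lies in a finished component. So they all lie in the current component, and whp no edge of $H$ arises in this way. Thus whp $H$ is contained in the 1-out $r$-graph.

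Hence $\Gamma_t$ whp embeds in the $(K+1)$-out $r$-graph, which therefore whp has a perfect matching. $\square$
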